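# Tunneling times and continuity of the phase transition for the hard-core model on the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the hard-core model on $\mathbb Z^2$ at an arbitrary fixed fugacity, together with its Glauber dynamics on large $K\times L$ toric grids of bounded aspect ratio. We prove that the mixing time is polynomial whenever the Gibbs measure on $\mathbb Z^2$ is unique, and equals $\exp((2s+o(1))\min\{K,L\})$ otherwise. Here $s$ is the surface tension, which we show to be positive exactly when phases coexist. In that case the tunneling time between the even and odd phases has the same exponent and is asymptotically exponentially distributed. We also prove that the phase transition is continuous: the order parameter is a continuous function of the fugacity, and at every transition point the Gibbs measure is unique and the influence of the boundary lies between two power laws.

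**Keywords:** hard-core model; tunneling times; mixing times; surface tension; continuous phase transition; crossing probabilities.

## 1 Introduction

**The hard-square lattice gas.** In the hard-core model with fugacity $\lambda>0$, each independent set $\eta$ of a graph has weight $\lambda^{|\eta|}$. On $\mathbb Z^2$ the two chessboard configurations $\mathbf e$ and $\mathbf o$ occupy the even and the odd sites. There is one Gibbs measure for small $\lambda$, while for large $\lambda$ an even and an odd phase coexist [11]. Series expansions [16, 2] predict a continuous transition at $\lambda\approx3.796$. Uniqueness has been proved for $\lambda<2.538$ [24] and coexistence for $\lambda>5.3506$ [5]. The nature of the transition between these values has remained open. No exact solution is known, and on other graphs the transition can be non-monotone [8] or of first order [10].

**Tunneling between the two phases.** Nardi, Zocca and Borst [22] studied the passage of the single-site dynamics from $\mathbf e$ to $\mathbf o$ on a fixed grid as $\lambda\to\infty$. On a $K\times L$ torus they showed that it takes time $\lambda^{\min\{K,L\}+1+o(1)}$, that this time is asymptotically exponential, and that the mixing time has the same exponent. Later work treated triangular lattices [25] and the critical configurations [1] in the same limit.

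For a gas, a large random-access network or a sampling algorithm, it is the fugacity that is fixed and the grid that is large. In this regime the mixing time is conjectured to switch from polynomial to exponential exactly where uniqueness is lost; see [6]. Strong spatial mixing, the usual route to rapid mixing, is known for $\lambda<2.538$ [24]. Slow mixing on tori was proved for large $\lambda$ in [7, 23] and for $\lambda>5.3646$ in [6]. Those contour arguments do not identify the exponential rate.

**Results for toric grids.** We prove that, at every fugacity, mixing is polynomial if and only if the Gibbs measure is unique. This includes the transition points. Throughout the coexistence regime we obtain the exact exponential rate of the tunneling and mixing times, and the exponential limit law. The energy barrier of [22] is replaced by the free energy of two interfaces winding around the torus.

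**Results for the infinite lattice.** The dynamical statements rest on new equilibrium results: the transition is continuous, and coexistence always comes with positive surface tension and exponentially small defects. We do not prove that there is only one transition point, and none of our results assumes it.

**Earlier methods used here.** The equilibrium part adapts the renormalization of crossing probabilities developed for the random-cluster model by Duminil-Copin, Sidoravicius and Tassion [13] and by Duminil-Copin and Tassion [14], and for the loop $O(n)$ model in [12]. The use of symmetric domains follows [3, 14].

The dynamical part uses four ideas from the Ising literature: the block recursion of Lubetzky and Sly [20], the passage from weak Poincaré inequalities to mixing of Ganguly and Gheissari [15], the sweep by thin bands of Martinelli [21] (see also [9]), and relaxation within a phase as in Gheissari and Sinclair [18]. The recursion in [20] needs crossing estimates next to arbitrary boundary conditions, which we do not have. We replace them by fractional moment bounds for typical boundary conditions.

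## 2 Overview and main results

### 2.1 Gibbs measures and surface tension

Distances are measured in the $\ell^\infty$ norm. Let $B_n(v)=v+[-n,n]^2$ and $B_n=B_n(0)$. The superscripts $+$ and $-$ denote the boundary conditions $\mathbf e$ and $\mathbf o$. The hard-core measures $\mu^\pm_{B_n}$ converge to extremal Gibbs measures $\mu^\pm$ [4, 17]. Put
$$\Delta_n(\lambda):=\mu^+_{B_n}(\eta_0=1)-\mu^-_{B_n}(\eta_0=1),\qquad \Delta(\lambda):=\lim_{n\to\infty}\Delta_n(\lambda).$$
There is more than one Gibbs measure exactly when $\lambda$ belongs to the *coexistence set* $\mathcal C:=\{\lambda:\Delta(\lambda)>0\}$.

For even $N$, let $Z^{ab}_{N,H}$ and $\mu^{ab}_{N,H}$ be the partition function and the measure of the cylinder $\mathbb Z_N\times[1,H]$, with boundary condition $a$ on row $0$ and $b$ on row $H+1$. The *surface tension* is
$$s=s(\lambda):=\lim_{H\to\infty}s_H,\qquad s_H:=\lim_{N\to\infty}\frac1N\log\frac{Z^{++}_{N,H}}{Z^{+-}_{N,H}}.$$
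Subsection 4.5 shows that the limits exist and that $0\le s\le\frac12\log(1+\lambda)$.

### 2.2 The dynamics on toric grids

Fix $\rho\ge1$. We consider tori $\mathbb Z_K\times\mathbb Z_L$ with $K,L$ even and $K\le L\le\rho K$, and write $\mu$ for their hard-core measure. All asymptotic statements refer to $K\to\infty$ with $\lambda$ and $\rho$ fixed.

In the Glauber dynamics $(X_t)$ each site is updated at rate one. If it has no occupied neighbor, it becomes occupied with probability $\lambda/(1+\lambda)$. In all other cases it becomes vacant. Up to a constant time change, this is the continuous-time version of the chain in [22]. Let $t_{\rm mix}$ be its worst-case mixing time at total variation distance $1/4$, and let $t_{\rm rel}$ be its inverse spectral gap.

At fixed $\lambda$ the single configuration $\mathbf o$ is atypical even in the odd phase, so the target must be a set. Two sites are *$*$-adjacent* if they are at distance one. Let $\mathcal E$ be the set of configurations $\eta$ for which every $*$-connected component of $\{v:\eta_v\ne\mathbf e_v\}$ has diameter at most $K/4$. Define $\mathcal O$ in the same way from $\mathbf o$. The *tunneling time* $\tau$ is the hitting time of $\mathcal O$ for the chain started at $\mathbf e$.

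### 2.3 Main results and proof outline

**Theorem 2.1 (Mixing time at every fugacity).** *For every $\lambda>0$ there is $C=C(\lambda,\rho)$ such that the following hold.*

1. *If $\lambda\notin\mathcal C$, then $t_{\rm mix}\le K^C$.*
2. *If $\lambda\in\mathcal C$, then $s>0$, and both $K^{-1}\log t_{\rm mix}$ and $K^{-1}\log t_{\rm rel}$ converge to $2s$.*
3. *In both cases, if $X_0$ is uniform on $\{\mathbf e,\mathbf o\}$, then the law of $X_{K^C}$ is at total variation distance $o(1)$ from $\mu$.*

**Theorem 2.2 (Asymptotic behavior of the tunneling time).** *Let $\lambda\in\mathcal C$. Then $\mu(\mathcal E)=\mu(\mathcal O)\to1/2$, and*

1. *for every $\varepsilon>0$, $\ \mathbb P\big(e^{(2s-\varepsilon)K}<\tau<e^{(2s+\varepsilon)K}\big)\to1$;*
2. *$K^{-1}\log\mathbb E\tau\to2s$;*
3. *$\tau/\mathbb E\tau$ converges in distribution to $\mathrm{Exp}(1)$.*

**Theorem 2.3 (Continuity of the phase transition).**

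1. *The set $\mathcal C$ is open and equals $\{\lambda:s(\lambda)>0\}$. Under $\mu^+$, two sites $u,v$ lie in the same $*$-connected component of $\{\eta\neq\mathbf e\}$ with probability at most $e^{-2s|u-v|}$.*
2. *The densities $\mu^\pm(\eta_0=1)$, and hence $\Delta$, are continuous functions of $\lambda\in(0,\infty)$.*
3. *There are absolute constants $c,C>0$ such that $\Delta_n\le Cn^{-c}$ for all $\lambda\notin\mathcal C$ and $n\geq 1$. At every boundary point of $\mathcal C$ one also has $\Delta_n\ge1/(8n+4)$.*

We encode the model as a monotone spin system on a triangulation, in which translation by one step exchanges the two signs. The system is therefore self-dual at every fugacity. A renormalization inequality leaves two possibilities. Either circuits of both signs appear at every scale under every boundary condition, or minority clusters have exponential tails. The first case gives uniqueness and polynomial mixing. In the second case the decay rate is $2s$, and it determines both the bottleneck of the dynamics and the cost of crossing it.

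Section 3 states the equilibrium estimates and Section 4 proves them, along with Theorem 2.3. Section 5 treats the dynamics, and Section 6 lists open questions.

## 3 Equilibrium estimates at fixed fugacity

The constants $c,C>0$ may change from line to line. In Subsections 3.2 and 4.1–4.3 they are absolute. Elsewhere they may depend on $\lambda$ and $\rho$, unless stated otherwise.

### 3.1 Spin representation: definitions and classical results

Set $\sigma_v=+$ if $\eta_v=\mathbf e_v$ and $\sigma_v=-$ otherwise. Add a vertex at the center of each face, join it to the four corners, and give it an independent fair spin. The resulting graph is a planar triangulation. The original vertices are called *sites*.

We identify a planar region with the vertices it contains, and $\partial B$ denotes the perimeter of a rectangle $B$. *Paths*, *circuits* and *clusters* refer to the triangulation unless stated otherwise. The sites of any path form a $*$-path. We write $\overset{\pm}{\longleftrightarrow}$ for connection by a path of the given sign. A *band* is the region between two rows, both included.

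For a finite set $D$, let $\mu_D^\xi$ be the measure with spins $\xi$ outside $D$. Only edges meeting $D$ impose constraints, so $\xi$ need not be admissible. A measure is *Gibbs in $D$* if its conditional law in $D$, given the other spins $\sigma$, is $\mu_D^\sigma$. We use the following standard facts; see [4, 17] for (P1)–(P3).

**(P1) Markov property.** The law $\mu_D^\xi$ in $D$ depends only on the sites that are nearest neighbors of sites of $D$. The Gibbs property also applies to random sets determined by the spins outside them. In particular, it applies to the unexplored side of a leftmost, highest or outermost path.

**(P2) Monotonicity.** The measure $\mu_D^\xi$ is positively associated (FKG) and stochastically increasing in $\xi$. Hence $\mu_D^+$ decreases to $\mu^+$ as $D$ grows, and $\mu_D^-$ increases to $\mu^-$. More generally, let $U\subset Q$, and suppose that $\xi=+$ at every site bordering $U$ which lies in $Q$ or at which $\zeta=+$. Then $\mu_U^\xi$ dominates $\mu_Q^\zeta$ on $U$.

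**(P3) Symmetry.** Lattice isometries that preserve parity are symmetries of the model. Those that reverse parity are symmetries when combined with a flip of all spins.

**(P4) Duality.** In a rectangle, a plus path joins two opposite sides if and only if no minus path joins the other two. In an annulus or a cylindrical band, a plus circuit winds around it if and only if no minus path joins its two boundary components.

**(P5) Finite energy.** A set $S$ of sites is entirely plus with probability at least $c^{|S|}$, under any measure that is Gibbs in the union of $S$ and the neighbors of its even sites.

Let $Q$ be a square of odd side length, with boundary condition $\zeta$ equal to plus along two opposite sides and minus along the other two. A quarter turn about its center reverses parity, so (P3) and (P4) give
$$\mu_Q^\zeta(\text{a minus path in $Q$ joins the two minus sides})=\tfrac12.\tag{3.1}$$

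**Lemma 3.1 (Isolated clusters).** *Let $B$ be a rectangle. Let $\nu$ be Gibbs in $D\subset B$, with all spins in $B\setminus D$ equal to plus. Obtain $\sigma^\circ$ from $\sigma$ by changing to plus all spins outside $B$ and all spins joined to $\partial B$ by a minus path in $B$. Then the law of $\sigma^\circ$ dominates $\mu_B^+$, and hence $\mu^+$. The same holds with $*$-paths.*

*Proof.* Let $\mathcal K$ be the set of minus vertices joined to $\partial B$. Let $U$ be what remains of $D$ after removing $\partial B$, $\mathcal K$ and the neighbors of $\mathcal K$. The set $U$ is determined from outside and is bordered by plus spins. Given $U$, the configuration $\sigma^\circ$ therefore has law $\mu_U^+$. ∎

### 3.2 Crossing estimates

Let $m\ge33$ be odd, and let $k$ be the largest even integer not exceeding $m/16$. Consider the band $\Sigma=\{0\le y\le m\}$, in the plane or in a cylinder of even circumference at least $2m$. Put $I_j=[jk,(j+1)k]\times\{0\}$. We call $I_0$ *blocked* if no minus path in $\Sigma$ joins it to the top row.

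**Lemma 3.2 (Blocking).** *Let $\nu$ be positively associated, Gibbs in the finite subsets of $\Sigma$, and invariant under $x\mapsto x+2$ and $x\mapsto-x$. Suppose that a plus path in $\Sigma$ joins $I_0$ to the top row with probability at least $1/4$. Then $I_0$ is blocked with probability at least $c_0:=288^{-2}$.*

The lemma does not depend on which sublattice is called even, so it can be applied after any lattice isometry. The same is true of Proposition 3.4 below.

Let $A_n(v)$ be the event that a minus circuit surrounds $v$ in the annulus $\{u:n\le|u-v|\le2n\}$. Throughout, $n_0$ is a large absolute constant.

**Proposition 3.3 (Circuits in a pure phase).** *There is $c_1>0$ such that $\mu^-(A_n(v))\ge c_1$ for all sites $v$ and all $n\ge n_0$. Moreover, $\mu^+$-almost surely there is no infinite minus cluster.*

**Proposition 3.4 (Pushing an interface).** *If $n_0\le h\le H\le N/2$, then*
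$$\mu^{-+}_{N,H}(\text{no minus path joins row }1\text{ to row }h)\ge e^{-CN/h}.$$

**Proposition 3.5 (Renormalization).** *Let $\alpha_n:=\mu^+_{B_{9n}}(A_n(0))$. There is an absolute constant $C_0\ge1$ such that, for $n\ge n_0$ and $N\ge20n$,*
$$\alpha_N\le(C_0\alpha_n)^{\lfloor N/(20n)\rfloor}.$$

### 3.3 The dichotomy and the surface tension

**Proposition 3.6 (Dichotomy).** *Let $\alpha:=1/(2C_0)$.*

*(a) If $\alpha_n\ge\alpha$ for all $n\ge n_0$, then $\Delta_n\le Cn^{-c}$ with absolute constants. In particular, $\lambda\notin\mathcal C$.*

*(b) Otherwise, every fugacity in some neighborhood of $\lambda$ belongs to $\mathcal C$. Uniformly in that neighborhood, for all sites $v$ and all $m$,*
$$\mu^+\big(v\overset{-}{\longleftrightarrow}\partial B_m(v)\big)\le Ce^{-cm}.\tag{3.2}$$

**Corollary 3.7 (Paths in tubes).** *Let $\lambda\notin\mathcal C$, $n\ge10n_0$ and $j\ge1$. Let $\Gamma$ be a lattice path with at most $jn$ steps, and let $\nu$ be Gibbs in the $n$-neighborhood of $\Gamma$. With probability at least $e^{-Cj}$, this neighborhood contains a plus path whose ends are within distance $n$ of the respective ends of $\Gamma$. If $\Gamma$ is a row of a cylinder of circumference at least $8n$, the same bound holds for a winding circuit. Both statements also hold for minus.*

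**Proposition 3.8 (Surface tension as a decay rate).** *For every $\lambda>0$ the following hold.*

*(a) Under $\mu^+$, a minus $*$-path joins two sites $u,v$ with probability at most $e^{-2s|u-v|}$.*

*(b) For every $\delta>0$ there are arbitrarily large even $n$ with $\mu^+\big(0\overset{-}{\longleftrightarrow}(n,0)\big)\ge e^{-(2s+\delta)n}$.*

*(c) $s>0$ if and only if $\lambda\in\mathcal C$.*

## 4 Proof of the equilibrium results

### 4.1 Proof of Lemma 3.2

Let $R_j=[(j-6)k,(j+7)k]\times[0,m]$. A path from $I_j$ to the top row reaches the top, left or right side of $R_j$ before leaving $R_j$. By the invariances of $\nu$, one of the following cases holds for all $j$ simultaneously.

*Case 1: with probability at least $1/12$, a plus path in $R_j$ joins $I_j$ to the top side.*

The square $Q=[-7k,m-7k]\times[0,m]$ contains $R_{-1}\cup R_1$. By FKG, with probability at least $1/144$ both $I_{-1}$ and $I_1$ are joined to the top by plus paths in $Q$. Condition on the leftmost such path from $I_{-1}$ and the rightmost such path from $I_1$.

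Let $U$ be the set of vertices that can be reached from $I_0$ in $Q$ while avoiding both paths. This set is unexplored and misses the vertical sides of $Q$. A minus path from $I_0$ to the top must stay in $U$. By (P2) and (3.1), such a path has conditional probability at most $1/2$. So $I_0$ is blocked with probability at least $1/288$.

*Case 2: with probability at least $1/12$, a plus path in $R_j$ joins $I_j$ to the left side.*

Let $F$ be the event that a plus path in $[-5k,2k]\times[0,m]$ joins $I_{-1}$ to the line $x=-5k$. Suppose first that $\nu(F)\ge1/288$. The translate of $F$ by $2k$ joins $I_1$ to the left side of $[-3k,4k]\times[0,m]$. Its mirror image under $x\mapsto k-x$ joins $I_{-1}$ to the right side of the same rectangle. Two such paths meet, and together they block $I_0$. By FKG this has probability at least $c_0$.

Suppose now that $\nu(F)<1/288$. With probability at least $1/144$, both $I_{-1}$ and $I_1$ are joined to the left side of $R_1$ by plus paths in $R_1$. Let $\gamma_1$ be the path from $I_{-1}$ closest to the bottom-left corner, and let $\gamma_2$ be the path from $I_1$ farthest from it. Outside $F$, the curve $\gamma_1$ meets the line $\ell=\{x=2k+\frac12\}$. Thus, with probability at least $1/288$, both paths exist and $\gamma_1$ meets $\ell$. Condition on such a pair.

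Define $U$ as in Case 1, now inside $R_1$. Because of $\gamma_2$, it meets $\partial R_1$ only on the left side and on the part $x<2k$ of the bottom side. Call a path in $U$ from $I_0$ to the left side a *traversal*. If $I_0$ is not blocked, there is a minus traversal. Let $\theta$ be the reflection in $\ell$, which reverses parity.

We claim that $\pi$ and $\theta\pi'$ share a vertex for any two traversals $\pi,\pi'$. Work in the rectangle $R_1\cup\theta R_1$, and let $u$ be the starting point of $\gamma_1$. The path $\pi$ avoids $\gamma_1$ and separates $u$ from the starting point of $\theta\pi'$. If $\theta\pi'$ avoided $\pi$, it would therefore avoid $\gamma_1$. It also avoids $\theta\gamma_1$. But $\gamma_1\cup\theta\gamma_1$ is connected, because $\gamma_1$ meets $\ell$, and it contains the points $u$ and $\theta u$, which $\theta\pi'$ separates. This contradiction proves the claim.

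The set $W=U\cap\theta U$ is symmetric and misses the perimeters of $R_1$ and $\theta R_1$. Hence, for each site $v$ bordering $W$, at least one of $v$ and $\theta v$ lies on $\gamma_1\cup\gamma_2$. In each such pair, assign plus to a site on $\gamma_1\cup\gamma_2$ and minus to the other. This defines a boundary condition $\zeta$ for $W$ which lies below the actual one. The measure $\mu_W^\zeta$ is invariant under $\theta$ combined with the spin flip.

Consider the event that some traversal is minus at all of its vertices in $W$. By the claim, this event is disjoint from its image under that symmetry, so its $\mu_W^\zeta$-probability is at most $1/2$. By (P2), a minus traversal has conditional probability at most $1/2$. So $I_0$ is blocked with probability at least $1/576$. ∎

### 4.2 Proof of Propositions 3.3 and 3.4

*Proposition 3.3.* Let $p^\pm$ be the $\mu^+$-probability that a path of sign $\pm$ in $\Sigma$ joins $I_0$ to the top row. By (P3), $p^-$ is the $\mu^-$-probability that a plus path joins $I_0+(1,0)$ to the top row. Since $\mu^+$ dominates $\mu^-$, we get $p^-\le2p^+$. Thus $p^-\le1/2$ or $p^+\ge1/4$. By Lemma 3.2, in either case $I_0$ is blocked with probability at least $c_0$.

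Take an odd $m\in\{n-1,n\}$. A path from $B_n(v)$ to $\partial B_{2n}(v)$ crosses one of four bands of width $m$, starting from one of a bounded number of copies of $I_0$. By FKG, all of these are blocked with probability at least some $c_1>0$. Now (P4) and (P3) give the first assertion.

Letting $n\to\infty$, we see that an infinite minus cluster has $\mu^+$-probability at most $1-c_1$. This probability is zero because $\mu^+$ is tail trivial. ∎

*Proposition 3.4.* Let $G_h$ be the event in the statement. We first show that
$$\mu^{-+}_{N,H}(G_{\lfloor3H/4\rfloor})\ge e^{-CN/H}.\tag{4.1}$$
Suppose that $H$ is even. The measure is then invariant under $y\mapsto H+1-y$ combined with the spin flip. Take the central band of odd height $m\in[H/4,H/3]$.

If a bottom segment $I_0$ is blocked with probability less than $1/2$, then its mirror image on the top row is joined to the bottom row by a plus path with probability at least $1/2$. Lemma 3.2, applied upside down, then shows that this top segment is blocked with probability at least $c_0$. In either case, FKG applied to $\lceil N/k\rceil$ translates shows that no minus path crosses the band with probability at least $e^{-CN/H}$. For odd $H$, set row $1$ to minus, which only lowers the measure, and argue in the remaining rows. This proves (4.1).

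On $G_h$, condition on the highest winding plus circuit in rows $1,\dots,h$. By (P2), for $h'<h$,
$$\mu^{-+}_{N,H}(G_{h'}\mid G_h)\ge\mu^{-+}_{N,h}(G_{h'}).$$
We can therefore iterate (4.1) until the height is at most $h$. The exponents grow geometrically, and their sum is $O(N/h)$. ∎

### 4.3 Proof of Proposition 3.5

Let $\nu=\mu^+_{B_{9N}}$ and $J=\lfloor N/(20n)\rfloor$. For $0\le i<J$ put $v_i=(20ni,0)$, and let $A=\bigcap_iA_n(v_i)$.

On $A_N(0)$, condition on the outermost minus circuit in its annulus. The law inside is dominated by $\mu^-$, so Proposition 3.3 and FKG give
$$\nu(A)\ge\alpha_Nc_1^J.\tag{4.2}$$

Let $F$ be the event that for no $i$ does a minus path join $B_{2n}(v_i)$ to $\partial B_{9n}(v_i)$. We claim that
$$\nu(F\mid A)\ge e^{-CJ}.\tag{4.3}$$
The event $A$ is determined by the spins with $|y|\le2n$. Given these spins, (P2) compares each of the regions $y\ge2n+1$ and $y\le-2n-1$ with a cylinder of circumference $20N$. Proposition 3.4 and (P4) then show that, with probability at least $e^{-CJ}$, both bands $2n+1\le\pm y\le3n$ contain plus left-right crossings of $B_{9N}$. Take the highest crossing in the upper band and the lowest in the lower band.

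Next consider the $2J$ squares
$$v_i+[2n+1,8n+2]\times[-3n,3n+1],\qquad v_i+[-8n-2,-2n-1]\times[-3n,3n+1].$$
Each has odd side length. Let $U$ be the part of one square lying strictly between the two crossings. Given the crossings and all spins outside $U$, a minus path in $U$ crosses that square horizontally with probability at most $1/2$, by (P2) and (3.1). If none of the squares is crossed in this way, then $F$ occurs. This costs a further factor $4^{-J}$ and proves (4.3).

The boxes $B_{9n}(v_i)$ are disjoint. Applying Lemma 3.1 in each, conditionally on the spins outside it, gives $\nu(A\cap F)\le\alpha_n^J$. Together with (4.2) and (4.3), this proves the proposition. ∎

### 4.4 Proof of Proposition 3.6 and Corollary 3.7

(a) By (P2), the event $A_r(0)$ has probability at least $\alpha$ under any measure that is Gibbs in $B_{9r}$, for $r\ge n_0$. Examine the scales $r=10^jn_0$ from the outside inward. Under $\mu^+_{B_n}$, a minus circuit surrounds the origin with probability at least $1-Cn^{-c}$. Inside the outermost such circuit, the law is dominated by $\mu^-_{B_n}$. Hence $\Delta_n\le Cn^{-c}$.

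(b) Fix $n\ge n_0$ with $\alpha_n<\alpha$. This inequality persists in a neighborhood of $\lambda$. In that neighborhood Proposition 3.5 gives $\alpha_N\le2^{-\lfloor N/(20n)\rfloor}$.

For $z\in\partial B_m$, let $u$ be the $\mu^+_{B_{m+1}}$-probability that a minus path in $B_m$ joins $0$ to $z$. There are sixteen points of $2m\mathbb Z^2$ on $\partial B_{4m}$. Two consecutive ones can be joined by two copies of this event, which are mirror images in the common side of their boxes. All the isometries involved preserve parity. The 32 copies together imply $A_{3m}(0)$, so (P2) gives $u^{32}\le\alpha_{3m}$. Summing over $z$,
$$\mu^+_{B_{m+1}}\big(0\overset{-}{\longleftrightarrow}\partial B_m\big)\le Ce^{-cm}.$$

By Lemma 3.1, this also bounds the $\mu^+$-probability that the minus cluster of $0$ meets $\partial B_m$ but not $\partial B_{m+1}$. The cluster is finite by Proposition 3.3, so summation gives (3.2) for even $v$. An odd minus site is occupied, so its four neighbors are minus, and (3.2) follows for odd $v$ as well.

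Thus minus crossings of large squares have vanishing probability under $\mu^+$. By symmetry, plus crossings have vanishing probability under $\mu^-$. By (P4), $\mu^+\ne\mu^-$. ∎

For Corollary 3.7, note that $\lambda\notin\mathcal C$ puts us in case (a). Let $r=\lfloor n/10\rfloor$. Choose $O(j)$ odd sites along $\Gamma$, with consecutive distances strictly between $r$ and $2r$. If $\Gamma$ is a row, choose them cyclically. Condition on the spins outside the neighborhood of $\Gamma$.

By (P3) and FKG, with probability at least $\alpha^{Cj}$ each chosen site is surrounded by a plus circuit at distance between $r$ and $2r$. Consecutive circuits have overlapping interiors, and neither can enclose the other, so they meet. Their union contains the required path or circuit. ∎

### 4.5 Proof of Proposition 3.8

The partition functions are traces of powers of primitive transfer matrices, so $s_H$ exists. A unit horizontal shift gives $Z^{++}=Z^{--}$ and $Z^{+-}=Z^{-+}$. Write $r_H=Z^{+-}_{N,H}/Z^{--}_{N,H}$.

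More generally, let $U$ be a subset of the cylinder containing row $1$, with minus spins on its complement above row $0$. Let $r(U)$ be the ratio of its partition functions with plus and with minus on row $0$. If $P_U$ denotes the measure with row $0$ vacant, then
$$r(U)=\frac{P_U(\text{all odd sites of row 1 are vacant})}{P_U(\text{all even sites of row 1 are vacant})}.$$
The event in the numerator is increasing and the one in the denominator is decreasing. By (P2), $r(U)$ increases with $U$. The ratio also increases if the top boundary condition is changed to plus, which gives $r_H\le1/r_H$. Therefore $s_H$ decreases to a limit $s\ge0$, starting from $s_1=\frac12\log(1+\lambda)$.

For $1\le h<H$, let $\mathcal A_h$ be the event that rows $h+1,\dots,H$ contain a winding minus circuit. Decompose according to the highest such circuit and the spins above it. The region $U$ below it satisfies $r_h\le r(U)\le r_H$. Since $Z^{-+}/Z^{++}=r_H$, we obtain
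$$r_hr_H\,\mu^{-+}_{N,H}(\mathcal A_h)\le\mu^{++}_{N,H}(\mathcal A_h)\le r_H^2.\tag{4.4}$$
This argument is valid for any fixed values of the center spins. Taking them all minus shows that the upper bound also holds for $*$-circuits.

(a) Let $n$ be even, and let $u_R$ be the $\mu^+_{B_R}$-probability that a minus $*$-path joins $0$ to $(n,0)$. Take $H=2R+2$ and let $N$ be a large multiple of $n$. Concatenating $N/n$ translates of this event, FKG and (4.4) give $u_R^{N/n}\le r_H^2$. Hence $u_R\le e^{-2s_Hn}\le e^{-2sn}$. Letting $R\to\infty$ proves (a) for this pair of sites.

Now let $u$ be even and $v$ arbitrary. Reflect in the lattice line through $v$ perpendicular to the longer coordinate of $v-u$. By FKG, the square of the probability in (a) is at most the probability that $u$ is joined to its image, which is at most $e^{-4s|u-v|}$. If $u$ is odd, replace it by a neighbor farther from $v$.

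(b) Take $H$ large and $h=\lfloor H/2\rfloor$. Proposition 3.4, upside down and with the signs exchanged, gives $\mu^{-+}_{N,H}(\mathcal A_h)\ge e^{-CN/H}$. By (4.4), as $N\to\infty$,
$$\mu^{++}_{N,H}(\mathcal A_h)\ge\exp\big(-(s_h+s_H+C/H+o(1))N\big).$$

On $\mathcal A_h$, a minus path crosses $[2,N-2]\times[1,H]$ horizontally. The law of this region in the cylinder is at most $(1+\lambda)^{5H}$ times its law under $\mu^+_{[1,N-1]\times[1,H]}$. Indeed, summing over the three remaining columns of the cylinder multiplies a weight by a factor in $[1,(1+\lambda)^{3H}]$, and the two remaining columns of the rectangle give a factor in $[1,(1+\lambda)^{2H}]$.

There are $H^2$ choices of endpoints. By (P2), some pair of endpoints is therefore joined under $\mu^+$ with a probability satisfying the same exponential lower bound. We may take the left endpoint even, by passing to a vertical neighbor. Reflection in column $N-2$ and FKG prove (b) with $n=2(N-4)$, provided $H$ is large enough.

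(c) If $\lambda\in\mathcal C$, then (b) and (3.2) give $s>0$. If $\lambda\notin\mathcal C$, then Corollary 3.7 gives $\mu^{++}_{N,H}(\mathcal A_1)\ge e^{-CN/H}$ for large $H$ and $N\ge 8H$. So $s_H\le C/H$ by (4.4). ∎

### 4.6 Proof of Theorem 2.3

Part 1 and the upper bound in part 3 are contained in Propositions 3.6 and 3.8.

For part 2, note that $\mu^+(\sigma_0=+)$ is a decreasing limit of continuous functions of $\lambda$, while $\mu^-(\sigma_0=+)$ is an increasing limit. The first is upper semicontinuous, the second is lower semicontinuous, and they are ordered. Both are therefore continuous wherever they agree, that is, at every point outside $\mathcal C$. On $\mathcal C$, Lemma 3.1 and (3.2) give, locally uniformly in $\lambda$,
$$0\le\mu^+_{B_m(v)}(\sigma_v=+)-\mu^+(\sigma_v=+)\le Ce^{-cm}.\tag{4.5}$$
So $\mu^+(\sigma_v=+)$ is continuous on $\mathcal C$ for both parities of $v$. The statement for $\mu^-$ follows from (P3).

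Finally, couple $\mu^+$ and $\mu^-$ monotonically. The two configurations differ at any given site with probability $\Delta$, and $B_n$ is bordered by $8n+4$ sites. By (P1) and (P2), $\Delta\le(8n+4)\Delta\,\Delta_n$. Thus $\Delta_n\ge1/(8n+4)$ on $\mathcal C$, and by continuity of $\Delta_n$ also on its boundary. ∎

## 5 Analysis of the dynamics on toric grids

We run the chains from all initial states with the same clocks and the same uniform variables. This coupling preserves the order of spins, so every chain lies between $X^{\mathbf o}$ and $X^{\mathbf e}$.

Test functions depend only on the spins at sites. For a measure $\nu$, let $\operatorname{Var}_Vf$ be the conditional variance of $f$ given the spins outside $V$. The Dirichlet form is $\mathcal D_\nu(f)=\sum_v\nu(\operatorname{Var}_{\{v\}}f)$. Throughout, $K$ is large.

### 5.1 The uniqueness regime (Proof of Theorem 2.1, part 1)

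In this subsection $\lambda\notin\mathcal C$ and $\nu=\mu_D^+$, where $D$ is an arbitrary subset of the torus. All estimates are uniform in $D$.

**Lemma 5.1 (Two blocks).** *Let $V=V_1\cup V_2$, and fix the spins outside $V$. Suppose that, with minus boundary condition on $V\setminus V_1$, the probability that no minus path in $V_1$ joins a neighbor of $V\setminus V_1$ to $V\setminus V_2$ is at least $p$. Then*
$$\operatorname{Var}_Vf\le\frac2p\,\nu\big(\operatorname{Var}_{V_1}f+\operatorname{Var}_{V_2}f\,\big|\,\sigma_{V^c}\big).$$

*Proof.* Take two boundary conditions on $V\setminus V_1$, and couple them monotonically with the minus one. Reveal one vertex at a time, exploring the minus cluster of $V\setminus V_1$ in the lowest configuration. When the exploration stops, the remaining region has the same boundary condition in all three configurations, and we fill it identically.

The two laws on $V\setminus V_2$ are thus at total variation distance at most $1-p$. Let $P_i$ be the conditional expectation given the spins outside $V_i$. On functions of mean zero we get $\|P_1P_2P_1\|\le1-p$. Hence
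$$\|P_1+P_2\|\le1+\|P_1P_2\|\le2-p/2,$$
which is the claim. ∎

Let $S$ be a rectangle with large shorter side $w$ and with aspect ratio bounded in terms of $\rho$. Let $\hat S$ be its $(w/10)$-neighborhood. Define $p_S(\sigma)$ as the $\mu_S^\xi$-probability of a plus crossing from bottom to top, where $\xi$ equals $\sigma$ on the rows just above and below $S$ and is minus along the two vertical sides.

**Lemma 5.2 (Typical boundary conditions).** *There are $\kappa,C>0$ such that $\nu(p_S^{-\kappa}\mid\sigma_{\hat S^c})\le C$.*

*Proof.* The function $p_S$ is increasing, so by (P2) we may assume that the measure is Gibbs in $\hat S$. Let $1\le j\le cw$ with $c$ small, and put $n=\lfloor w/(100j)\rfloor$. On the row just below $S$, choose $j$ odd sites $v$ whose boxes $B_{9n}(v)$ are disjoint and lie within the horizontal range of $S$.

An *arch at $v$* is a plus path in $S\cap\{u:n\le|u-v|\le2n\}$ which joins the bottom row of $S$ on the left of $v$ to that row on the right of $v$. Let $q_v(\sigma)$ be the probability of an arch in the half-box $S\cap B_{9n}(v)$, with boundary condition $\sigma$ below and minus on the other three sides.

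Every plus circuit around this annulus contains an arch. So $q_v$ has mean at least $\alpha$ under $\mu^-_{B_{9n}(v)}$, and $q_v\ge\alpha/2$ with probability at least $\alpha/2$. Since $q_v$ is increasing, the same holds given any spins outside $B_{9n}(v)$.

Repeat the construction on the row just above $S$. Except on an event of probability $2(1-\alpha/2)^j$, there are a site $v$ below and a site $v'$ above with $q_v,q_{v'}\ge\alpha/2$.

Apply Corollary 3.7 to a tube of radius $\lfloor n/4\rfloor$ inside $S$, running from $v+(0,\lfloor n/2\rfloor)$ to $v'-(0,\lfloor n/2\rfloor)$. The resulting plus path meets every arch at $v$ and every arch at $v'$. FKG in $S$ gives $p_S\ge(\alpha/2)^2e^{-Cj}$.

By (P5) we always have $p_S\ge e^{-Cw}$, using a crossing with odd endpoints whose other sites are interior to $S$. After enlarging $C$, the conditional probability that $p_S<e^{-Cj}$ is therefore at most $2(1-\alpha/2)^j$ for every $j\ge1$. This gives the moment bound. ∎

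**Proposition 5.3 (Weak Poincaré inequality).** *There is $b$ such that, whenever $|f|\le1$,*
$$\operatorname{Var}_\nu f\le K^b\,\mathcal D_\nu(f)+K^{-12}.$$

*Proof.* We apply Lemma 5.1 recursively, rounding lengths to integers.

- Cover the torus by two bands of height $3L/4$, which overlap in two bands of height $L/4$. Corollary 3.7 provides winding plus circuits in both overlaps, so we may take $p=c$.
- Cover each band by two rectangles of width $3K/4$, which overlap in two rectangles $S,S'$. By (P2) we may take $p=p_Sp_{S'}$.
- Given a rectangle whose longer side, of length $w$, is horizontal, cover it by its left and right three quarters. Let $S,S'$ be the leftmost and rightmost quarters of the overlap. We may take $p=\max\{p_S,p_{S'}\}$. If the longer side is vertical, rotate this construction.

Stop when $w$ falls below a large constant. In a final rectangle, the variance is at most a constant times the sum of the expected single-site variances, by irreducibility.

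Each factor $p$ depends only on the spins outside the region being divided. It can therefore be moved inside all later conditional expectations. We obtain
$$\operatorname{Var}_\nu f\le C\sum_{\text{chains}}\nu\Big(W\sum_{v\in R}\operatorname{Var}_{\{v\}}f\Big).\tag{5.1}$$
The sum runs over the nested chains of regions in the recursion, $R$ is the last rectangle of the chain, and $W$ is the product of its factors $2/p$. Each chain has length $O(\log K)$, so there are at most $K^C$ chains.

Fix a chain and a point $z\in R$, and let $w_i$ be the longer side of its $i$-th rectangle. The two strips of that rectangle are about $w_i/4$ apart. So one of them, call it $S_i$, satisfies
$$\hat S_i\subset\{u:w_i/20\le|u-z|\le2w_i\}.$$
We bound the corresponding factor of $W$ by $2/p_{S_i}$.

Since $w_{i+2}\le\frac45w_i$, the sets $\hat S_i$ with $i$ in one residue class modulo $40$ are disjoint. Within each class we apply Lemma 5.2 successively. Hölder's inequality over the forty classes and the two strips of the second step then yields $\nu(W^{\kappa/42})\le K^C$.

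Splitting (5.1) according to whether $W\le t$ gives
$$\operatorname{Var}_\nu f\le K^C\big(t\,\mathcal D_\nu(f)+t^{-\kappa/42}\big).$$
Take $t$ to be a large power of $K$. ∎

To conclude, we release the sites one at a time, as in [15]. Enumerate them as $v_1,\dots,v_{KL}$, and let $\nu_j$ be the measure in which the sites after $v_j$ are frozen to plus. Let $P^j_t$ be the corresponding semigroup. Then $\nu_{j-1}=\nu_j(\,\cdot\mid\sigma_{v_j}=+)$, and the conditioning event has probability at least $c$.

For $|g|\le1$, the spectral theorem gives $\mathcal D_{\nu_j}(P^j_tg)\le1/t$. With $t=K^{b+12}$, Proposition 5.3 yields
$$|\nu_{j-1}(P^j_tg)-\nu_j(g)|\le C\big(\operatorname{Var}_{\nu_j}P^j_tg\big)^{1/2}\le CK^{-6}.$$

Start from $\mathbf e$ and run the dynamics $P^1,\dots,P^{KL}$ in turn, each for time $t$. At time $T=KLt$, this process is within total variation distance $CK^{-4}$ of $\mu$. It lies above $X^{\mathbf e}$, because its frozen sites are plus. Therefore
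$$\mathbb P(X^{\mathbf e}_T(v)=+)\le\mu(\sigma_v=+)+CK^{-4}.$$
By (P3), the opposite bound holds for $X^{\mathbf o}$. Summing over $v$ gives $\mathbb P(X_T^{\mathbf e}\ne X_T^{\mathbf o})\le CK^{-2}$. This proves part 1 of Theorem 2.1, and part 3 for $\lambda\notin\mathcal C$. ∎

### 5.2 The coexistence regime: barriers and wells

From now on $\lambda\in\mathcal C$, so that $s>0$. We use the theorem of Georgii and Higuchi [17]: *every Gibbs measure of the hard-core model on $\mathbb Z^2$ is a mixture of $\mu^+$ and $\mu^-$.*

**Lemma 5.4 (Cost of a winding circuit).** *Fix $\delta>0$. Let $S$ be a horizontal band of the torus, with height at most $L/2$ and at least a large constant. For any boundary condition, the probabilities $q^\pm$ that $S$ contains a winding circuit of sign $\pm$ satisfy*
$$\min\{q^+,q^-\}\ge e^{-(2s+\delta)K},\qquad\max\{q^+,q^-\}\ge e^{-(s+\delta)K}.$$
*Moreover, $\mu(\mathcal E)=e^{-o(K)}$.*

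*Proof.* By Proposition 3.8(a), plus $*$-clusters have exponential tails under $\mu^-$. Planar duality then gives a unique infinite nearest-neighbor minus cluster. By FKG, any two even sites both belong to it with probability bounded away from zero.

For even $n$, let $F^-$ be the event that a minus path in $B_R$ joins $0$ to $(n,0)$. Let $\tilde F^-\subset F^-$ be the same event for nearest-neighbor paths. Let $F^+$ and $\tilde F^+$ be their images under a vertical unit shift combined with the spin flip. Using Proposition 3.8(b), choose first $n$ and then $R$ so large that
$$\mu^+(F^-)>e^{-(2s+\delta)n},\qquad\mu^-(\tilde F^-)>2e^{-\delta n}.$$
Every mixture $\nu$ of $\mu^+$ and $\mu^-$ then satisfies
$$\min_\pm\nu(F^\pm)>e^{-(2s+\delta)n},\qquad\max_\pm\nu(\tilde F^\pm)>e^{-\delta n}.\tag{5.2}$$
By the Georgii–Higuchi theorem and compactness, there is $R'$ such that (5.2) holds for every measure that is Gibbs in $B_{R'}$.

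Place $\lfloor K/n\rfloor$ translates of these events along the middle of $S$, and close the remaining gap using (P5). FKG gives
$$q^\pm\ge c_\delta\,e^{-(2s+\delta)K},\qquad q^+q^-\ge c_\delta\,e^{-(2s+2\delta)K}.$$
As $\delta$ is arbitrary, the first assertion follows.

On the torus, $\mu(\tilde F^+)=\mu(\tilde F^-)$ by (P3), so both exceed $e^{-\delta n}$. The same holds for the rotated events. Concatenating them, we obtain a grid of nearest-neighbor plus circuits with mesh about $K/8$, with probability at least $c_\delta e^{-C\delta K}$, where $C$ does not depend on $\delta$. Minus $*$-paths cannot cross this grid, so $\mathcal E$ occurs. ∎

For $d\le K-5$, let $\mathcal E_d$ be the set of configurations whose periodic lift to $\mathbb Z^2$ has no minus $*$-cluster of diameter greater than $d$. Diameters below are measured in this lift. The set $\mathcal E_d$ is increasing, and $\mathcal E=\mathcal E_{\lfloor K/4\rfloor}$. By (P4), $\mathcal E_d$ is disjoint from the corresponding set $\mathcal O_d$ for the other sign. Let $\partial\mathcal E_d$ consist of the configurations in $\mathcal E_d$ from which one update can lead out of $\mathcal E_d$.

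**Proposition 5.5 (Lower bound for the barrier).** *For $d\le K-5$, we have $\mu(\partial\mathcal E_d)\le K^Ce^{-2sd}$.*

*Proof.* For any subset $D$ of the torus, any site $u$ and any $a\ge0$,
$$\mu_D^+\big(\text{the minus $*$-cluster of $u$ has diameter in }[a,K-5]\big)\le K^6e^{-2sa}.\tag{5.3}$$
Indeed, such a cluster lies in the interior of one of at most $K^2$ squares of side $K-3$. In that square we apply Lemma 3.1, and then Proposition 3.8(a) to at most $K^4$ pairs of sites.

Suppose that an update at $v$ leads out of $\mathcal E_d$. In the new lifted configuration, take a minimal minus $*$-path whose ends are at distance $d+1$. It contains exactly one lift of $v$. So, before the update, $v$ was $*$-adjacent either to one cluster of diameter $d$, or to two distinct lifted clusters whose diameters sum to at least $d-1$. These two clusters are also distinct on the torus, since otherwise their diameter would be at least $K-2$.

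Given the first cluster, the spins outside it and its $*$-neighbors have a law of the form $\mu_D^+$. Apply (5.3) to each cluster in turn. Then sum over $v$, its $*$-neighbors and the two diameters. ∎

Counting the expected number of exits in the stationary chain, and using Lemma 5.4, we get for $\lfloor K/4\rfloor\le d\le K-5$
$$\mathbb P_{\mu(\cdot\mid\mathcal E_d)}(X\text{ leaves }\mathcal E_d\text{ by time }t)\le\frac{tKL\,\mu(\partial\mathcal E_d)}{\mu(\mathcal E_d)}\le t\,e^{-2sd+o(K)}.\tag{5.4}$$

**Lemma 5.6 (Thin regions).** *In a band of height $h$, or a square of side $h<K$, the inverse spectral gap is at most $K^Ce^{Ch}$ for every boundary condition.*

*Proof.* We use canonical paths [19]. To pass from $\eta$ to $\eta'$, first empty column $0$. For $i=1,2,\dots$, empty columns $i$ and $i+1$ and then fill column $i$ as in $\eta'$. Finally fill column $0$.

Outside three columns, each intermediate configuration $\zeta$ agrees with $\eta'$ on one side and with $\eta$ on the other. Let $\zeta'$ make the opposite choice and be empty on those three columns. It is admissible. The pair $(\eta,\eta')$ is determined by $\zeta$, $\zeta'$, $i$ and $O(h)$ further bits, and its weight is at most $e^{Ch}$ times that of $(\zeta,\zeta')$. The congestion is therefore at most $K^Ce^{Ch}$. ∎

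Let $\pi=\mu(\,\cdot\mid\mathcal E)$, and let $t_0$ be a large power of $K$. Define $\mathcal G$ as the set of states $x$ such that, with probability at least $1-1/K$, the chain $X^x$ stays in $\mathcal E$ up to time $t_0$ and $X^x_{t_0}=X^{\mathbf e}_{t_0}$. This is an increasing subset of $\mathcal E$. Let $\mathcal G'\subset\mathcal O$ be its counterpart for the other sign.

**Proposition 5.7 (Relaxation within a phase).** *The law of $X^{\mathbf e}_{t_0}$ is at total variation distance $o(1)$ from $\pi$, and $\pi(\mathcal G)\to1$. In particular, $\mu(\mathcal G)=e^{-o(K)}$.*

*Proof.* Let $r=\lceil C\log K\rceil$ with $C$ large. The chain $X^{\mathbf e}$ lies below the chain frozen to plus outside $B_r(v)$. By Lemma 5.6 and (4.5), a suitable choice of $t_0$ gives
$$\mathbb P(X^{\mathbf e}_{t_0}(v)=+)\le\mu^+(\sigma_v=+)+K^{-10}.$$

Next, $\pi(\sigma_v=+)\ge\mu^+(\sigma_v=+)$. To see this, explore the minus $*$-clusters of the perimeter of $B_{\lfloor K/4\rfloor+1}(v)$, as in Lemma 3.1. On $\mathcal E$ they do not contain $v$. Given all spins outside the unexplored set $U$, the law in $U$ is $\mu_U^+$ conditioned on an increasing event. By FKG this dominates $\mu^+$.

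By (5.4), the chain $X^\pi$ stays in $\mathcal E$ up to time $t_0$, except with probability $e^{-cK}$. Until it leaves, it agrees with the chain restricted to $\mathcal E$, for which $\pi$ is stationary. Since $X^\pi\le X^{\mathbf e}$, summing the differences of the marginals gives $\mathbb P(X^\pi_{t_0}\ne X^{\mathbf e}_{t_0})\le CK^{-8}$. The assertions follow from Markov's inequality and Lemma 5.4. ∎

The next result gives the matching upper bound for the barrier. It also shows that the barrier for reaching one of the two phases, from anywhere, is at most about half as high.

**Proposition 5.8 (Upper bound for the barrier and absence of other deep wells).** *Fix $\delta>0$. For large $K$,*
$$\mu(f^2)\le e^{(2s+\delta)K}\,\mathcal D_\mu(f)\quad\text{if }f=0\text{ on }\mathcal G,$$
$$\mu(f^2)\le e^{(s+\delta)K}\,\mathcal D_\mu(f)\quad\text{if }f=0\text{ on }\mathcal G\cup\mathcal G'.$$

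*Proof.* Let $h=\lfloor\varepsilon K\rfloor$ with $\varepsilon$ small. For $0\le j<J:=\lfloor L/h\rfloor$, let $S_j$ be the band of rows $jh+1,\dots,(j+1)h$. Starting from any configuration, perform the following resampling moves.

*Step 1.* Resample $S_0$. By Lemma 5.4, it then contains a winding plus circuit with probability at least $e^{-(2s+\delta/2)K}$.

*Step 2.* For $j=0,\dots,J-2$, consider the band formed by $S_j$ and $S_{j+1}$. Resample its part strictly above its lowest winding plus circuit, doing nothing if there is no such circuit.

Suppose that $S_j$ contains a winding plus circuit before this move. By (P2) and Proposition 3.4, applied upside down, $S_{j+1}$ contains one afterwards with probability at least $e^{-C/\varepsilon}$. The lowest circuit lies in $S_j$ and is not affected by this move or the later moves of this step. So, with probability bounded below in terms of $\varepsilon$ and $\rho$, every $S_j$ ends up containing a winding plus circuit. On this event every minus cluster has vertical extent less than $3h$.

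*Step 3.* Mark rows around the torus with gaps between $10h$ and $20h$. In each band between consecutive marked rows, keep those two rows, the minus clusters in the band that meet them, and the neighbors of these clusters. Resample the rest.

The retained clusters lie within distance $3h$ of the marked rows. If they were changed to plus, the new configuration would have a law of the form $\mu_U^+$, which dominates $\mu$.

*Step 4.* Resample the $3h$-neighborhood of each marked row. The outcome has the same law whether or not the retained clusters were changed to plus. These moves preserve both $\mu$ and the stochastic order. The final law therefore dominates $\mu$, and it gives the increasing set $\mathcal G$ probability at least $\mu(\mathcal G)=e^{-o(K)}$.

From any initial configuration, this sequence thus ends in $A=\mathcal G$ with probability at least $p=e^{-(2s+\delta/2)K-o(K)}$. Now also allow the moves with the signs exchanged, and use the sign that is more likely in Step 1. Then we reach $A=\mathcal G\cup\mathcal G'$ with probability at least $p=e^{-(s+\delta/2)K-o(K)}$.

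Let $P_1,\dots,P_q$ be all these moves, where $q$ is bounded in terms of $\varepsilon$ and $\rho$. Each resamples a set determined from outside, so each is a conditional expectation in $L^2(\mu)$. Each acts within a fixed band of height at most $20h$. Lemma 5.6 therefore gives
$$\langle f,(1-P_i)f\rangle\le K^Ce^{C\varepsilon K}\mathcal D_\mu(f).$$

The reversible chain $P=q^{-1}\sum_iP_i$ hits $A$ within $q$ steps with probability at least $pq^{-q}$, from every state. Its kernel killed on $A$ thus has norm at most $(1-pq^{-q})^{1/q}$. For $f$ vanishing on $A$, this gives
$$pq^{-q-1}\mu(f^2)\le\langle f,(1-P)f\rangle\le K^Ce^{C\varepsilon K}\mathcal D_\mu(f).$$
It remains to choose $\varepsilon$ with $C\varepsilon<\delta/2$. ∎

### 5.3 Tunneling and mixing (Proof of Theorem 2.2 and Theorem 2.1, parts 2 and 3)

Let $\tau_A$ denote the hitting time of a set $A$. Proposition 5.8 bounds from below the smallest eigenvalue of the dynamics killed on $A$. Every configuration has $\mu$-probability at least $e^{-CK^2}$. Hence, for every $\delta>0$ and large $K$,
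$$\max_x\mathbb P_x(\tau_{\mathcal G}>t)\le\exp\big(CK^2-te^{-(2s+\delta)K}\big),\tag{5.5}$$
$$\max_x\mathbb P_x(\tau_{\mathcal G\cup\mathcal G'}>t)\le\exp\big(CK^2-te^{-(s+\delta)K}\big).\tag{5.6}$$
By symmetry, (5.5) also holds for $\mathcal G'$.

*Weight of the two phases.* Let $f$ be the indicator of the complement of $\mathcal E_{K-5}\cup\mathcal O_{K-5}$. Proposition 5.5 gives $\mathcal D_\mu(f)\le K^Ce^{-2sK}$. The second inequality of Proposition 5.8, with $\delta<s$, then gives $\mu(f)\to0$. By (5.3), also $\mu(\mathcal E_{K-5}\setminus\mathcal E)\to0$. Hence $\mu(\mathcal E)=\mu(\mathcal O)\to1/2$. Together with Proposition 5.7, this proves part 3 of Theorem 2.1.

*Mixing time.* The indicator of $\mathcal E_{K-5}$, used as a test function, gives $t_{\rm rel}\ge K^{-C}e^{2sK}$. Moreover $t_{\rm mix}\ge t_{\rm rel}\log2$ [19].

Conversely, by (5.5) the chain $X^{\mathbf o}$ visits $\mathcal G$ before time $e^{(2s+2\delta)K}$ with probability tending to one. At that time all chains lie above it. By the definition of $\mathcal G$, they all coalesce within a further time $t_0$ with probability at least $1-1/K$. This proves part 2 of Theorem 2.1.

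*Order of magnitude of $\tau$.* The chain $X^{\mathbf e}$ lies above the chain started from $\mu(\,\cdot\mid\mathcal E_{K-5})$, and $\mathcal E_{K-5}$ is increasing and disjoint from $\mathcal O$. So (5.4) gives $\mathbb P(\tau\le t)\le te^{-2sK+o(K)}$. In the other direction, $\tau\le\tau_{\mathcal G'}$ and (5.5) applies. This proves parts 1 and 2 of Theorem 2.2.

*Asymptotic exponentiality.* Put $F(t)=\mathbb P(\tau>t)$ and $R=e^{3sK/2}$. Since $\mathcal O$ is decreasing and $\mathbf e$ is the maximal state, $F(t+u)\le F(t)F(u)$.

For $x\in\mathcal G$, the definition of $\mathcal G$ gives $\mathbb P_x(\tau_{\mathcal O}>u)\ge F(u)-1/K$. By (5.6), the chain visits $\mathcal G\cup\mathcal G'$ during $[t,t+R]$ with probability $1-o(1)$. On the event $\{\tau>t+R\}$, this visit must be to $\mathcal G$. The strong Markov property therefore yields, uniformly in $t$ and $u$,
$$F(t+R)F(u)-o(1)\le F(t+u)\le F(t)F(u).\tag{5.7}$$

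Choose $T$ with $F(T)=e^{-1}$. By part 1, $R/T\to0$. Let $g$ be any subsequential pointwise limit of the nonincreasing functions $t\mapsto F(Tt)$. By (5.7), $g(t+u)=g(t)g(u)$ whenever $t$ is a continuity point of $g$. For such $t$ and any $u>0$,
$$g(t)^{\lfloor u/t\rfloor+1}\le g(u)\le g(t)^{\lfloor u/t\rfloor}.$$
Let $t\downarrow0$ along continuity points and use $g(1)=e^{-1}$. We find $g(u)=e^{-u}$.

Thus $\tau/T$ converges in distribution to $\mathrm{Exp}(1)$. The bound $F(jT)\le e^{-j}$ gives uniform integrability, so $\mathbb E\tau/T\to1$. This proves part 3 of Theorem 2.2. ∎

## 6 Conclusions

For the hard-core model on the square lattice, phase coexistence, positive surface tension and exponentially slow mixing on tori are equivalent at every fugacity. When they hold, the surface tension gives the exponential rate of the tunneling time. When they fail, mixing is polynomial. Every transition between the two regimes is continuous.

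Whether $\mathcal C$ is a half-line remains open. By Theorem 2.3, it would suffice to show that $s(\lambda)$ is nondecreasing. We have also not treated the open and cylindrical grids of [22], where a single interface can end on the boundary. We expect the exponents $s\min\{K,L\}$ for the open grid and $s\min\{K,2L\}$ for the cylinder of circumference $K$. A proof would require a version of Proposition 3.8 near a free boundary.

## References

[1] S. Baldassarri, V. Jacquier, A. Zocca. Critical configurations of the hard-core model on square grid graphs. arXiv preprint, 2023.

[2] R. J. Baxter, I. G. Enting, S. K. Tsang. Hard-square lattice gas. *J. Stat. Phys.* 22 (1980).

[3] V. Beffara, H. Duminil-Copin. The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. *Probab. Theory Related Fields* 153 (2012).

[4] J. van den Berg, J. E. Steif. Percolation and the hard-core lattice gas model. *Stochastic Process. Appl.* 49 (1994).

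[5] A. Blanca, Y. Chen, D. Galvin, D. Randall, P. Tetali. Phase coexistence for the hard-core model on $\mathbb Z^2$. *Combin. Probab. Comput.* 28 (2019).

[6] A. Blanca, D. Galvin, D. Randall, P. Tetali. Phase coexistence and slow mixing for the hard-core model on $\mathbb Z^2$. *Proc. RANDOM* (2013); arXiv:1211.6182.

[7] C. Borgs, J. Chayes, A. Frieze, J. H. Kim, P. Tetali, E. Vigoda, V. Vu. Torpid mixing of some Monte Carlo Markov chain algorithms in statistical physics. *Proc. FOCS* (1999).

[8] G. Brightwell, O. Häggström, P. Winkler. Nonmonotonic behavior in hard-core and Widom–Rowlinson models. *J. Stat. Phys.* 94 (1999).

[9] F. Cesi, G. Guadagni, F. Martinelli, R. H. Schonmann. On the two-dimensional stochastic Ising model in the phase coexistence region near the critical point. *J. Stat. Phys.* 85 (1996).

[10] E. Davies, J. S. Sandhu, B. Tan. First-order phase transitions in the hard-core model. arXiv:2608.00449.

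[11] R. L. Dobrushin. The problem of uniqueness of a Gibbsian random field and the problem of phase transitions. *Funct. Anal. Appl.* 2 (1968).

[12] H. Duminil-Copin, A. Glazman, R. Peled, Y. Spinka. Macroscopic loops in the loop $O(n)$ model at Nienhuis' critical point. *J. Eur. Math. Soc.* 23 (2021).

[13] H. Duminil-Copin, V. Sidoravicius, V. Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. *Comm. Math. Phys.* 349 (2017).

[14] H. Duminil-Copin, V. Tassion. Renormalization of crossing probabilities in the planar random-cluster model. *Mosc. Math. J.* 20 (2020).

[15] S. Ganguly, R. Gheissari. Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.

[16] D. S. Gaunt, M. E. Fisher. Hard-sphere lattice gases. I. Plane-square lattice. *J. Chem. Phys.* 43 (1965).

[17] H.-O. Georgii, Y. Higuchi. Percolation and number of phases in the two-dimensional Ising model. *J. Math. Phys.* 41 (2000); arXiv:math/9907186.

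[18] R. Gheissari, A. Sinclair. Low-temperature Ising dynamics with random initializations. *Ann. Appl. Probab.* 33 (2023).

[19] D. A. Levin, Y. Peres. *Markov Chains and Mixing Times*, 2nd edition. AMS, 2017.

[20] E. Lubetzky, A. Sly. Critical Ising on the square lattice mixes in polynomial time. *Comm. Math. Phys.* 313 (2012).

[21] F. Martinelli. On the two-dimensional dynamical Ising model in the phase coexistence region. *J. Stat. Phys.* 76 (1994).

[22] F. R. Nardi, A. Zocca, S. C. Borst. Hitting time asymptotics for hard-core interactions on grids. *J. Stat. Phys.* 162 (2016); arXiv:1503.06757.

[23] D. Randall. Slow mixing of Glauber dynamics via topological obstructions. *Proc. SODA* (2006).

[24] A. Sinclair, P. Srivastava, D. Štefankovič, Y. Yin. Spatial mixing and the connective constant: optimal bounds. *Probab. Theory Related Fields* 168 (2017).

[25] A. Zocca. Tunneling of the hard-core model on finite triangular lattices. arXiv:1701.07004.
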